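\documentclass{amsart}
\usepackage{times,amssymb}

\newcounter{lemma}
\newtheorem{Theorem}[lemma]{Theorem}
\newtheorem{Lemma}[lemma]{Lemma}
\newtheorem{Corollary}[lemma]{Corollary}
\newtheorem{Proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Notation}[lemma]{Notation}
\newtheorem{Remark}[lemma]{Remark}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\LP{\mathcal P}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Sp{\mathrm{Sp}}
\def\ord{\mathrm{ord}}
\def\Hom{\mathrm{Hom}}
\def\nn{\mathsf n}
\def\nb{\overline{\mathsf n}}
\def\dd{\mathsf t}
\def\one{\mathbf 1}
\def\SM#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Common zeros of $3$-adic $L$-functions]{Manin symbols and common
zeros of $3$-adic $L$-functions of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

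\begin{abstract}
Let $f$ be a cuspidal Hecke eigenform of level one and arbitrary weight.
We prove that the two $3$-adic $L$-functions of $f$ have no common zero
at a non-critical character and no common multiple zero at a critical
one. Thus the $3$-adic $L$-function of Perrin-Riou is nonzero at every
non-critical integer, and its zero at the center is simple when the root
number is $-1$. We also deduce that its order at each critical character
equals the rank of the Selmer group, as her conjecture predicts.
\end{abstract}
\maketitle

\begin{section}{Introduction}

Let $f=\sum a_nq^n$ be a normalized cuspidal Hecke eigenform of weight
$k$ on $\SL(2,\Z)$ and let $p$ be a prime. Fix embeddings of
$\overline\Q$ into $\mathbb C$ and $\overline\Q_p$, and let $\alpha$ and
$\beta$ be the roots of $X^2-a_pX+p^{k-1}$. When $a_p$ is not a $p$-adic
unit, the construction of Amice--V\'elu and Vi\v sik
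\cite{AV,Visik,MTT} gives two \emph{$p$-adic $L$-functions} $L_\alpha$
and $L_\beta$. They are analytic functions of a continuous character
$\eta:\Z_p^\times\to\overline\Q_p^\times$. We call $\eta$
\emph{critical} if $\eta(x)=x^j\psi(x)$ with $0\le j\le k-2$ and $\psi$
of finite order, say of conductor $p^\nu$. At such a character,
\begin{equation}\label{eq: interpolation}
  L_\alpha(\eta)=\E_\alpha(\eta)\,c(\eta)\,L(f,\overline\psi,j+1),
\end{equation}
where $c(\eta)\neq0$ does not depend on the root and
$$
  \E_\alpha(\eta)=\begin{cases}
  (1-p^j/\alpha)(1-p^{k-2-j}/\alpha),&\text{if }\nu=0,\\
  \alpha^{-\nu},&\text{if }\nu>0.\end{cases}
$$

The functions $L_\alpha$ and $L_\beta$ may have infinitely many zeros,
and the arithmetic lies in the zeros that they share. Indeed, they are
the coordinates of Perrin-Riou's $L$-function with values in the
Dieudonn\'e module of $f$. Her conjectures \cite{PR-points,PR-book}
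predict that the order of the pair $(L_\alpha,L_\beta)$ at a critical
character is the rank of a Bloch--Kato Selmer group. At a non-critical
integer, the pair should be a nonzero $p$-adic regulator. (See
\cite{Gealy} for the relation with Beilinson's classes.) This last
expectation is the analogue for $f$ of the conjectured nonvanishing of
$\zeta_p(3),\zeta_p(5),\ldots$. For elliptic curves, the problem of
locating all common zeros was raised by Greenberg and refined by Kurihara
and Pollack. (See \cite{Pollack,KP}.)

Upper bounds for these orders of vanishing are hard to obtain, because
Kato's Euler system \cite{Kato} bounds Selmer groups by $L$-functions and
not conversely. In weight two, Kobayashi's formula \cite{Kobayashi}
gives a simple zero at the center once the complex $L$-function is known
to have one. For a single form one can compute. To pass from one form to
infinitely many, one uses congruences, either between ordinary forms
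\cite{GV,EPW} or between forms whose residual representation is
irreducible \cite{Nakamura,FW}. Level one at $p=3$ lies outside both
settings, since every $f$ is then non-ordinary and residually reducible.
We know of no earlier result that locates the common zeros in this case
for all weights.

In this paper we will settle the problem for level one and $p=3$. We
show that
$$
  (L_\alpha(\eta),L_\beta(\eta))\neq(0,0)
$$
for every $f$ and every non-critical $\eta$, and that the pair vanishes
to order at most one at every critical $\eta$. For instance, if
$k=2m+2\equiv2\pmod4$, so that both functions vanish at the center
$\eta=x^m$, then
$$
  \left(1-\frac{3^m}\alpha\right)^{-2}L_\alpha'(x^m)\neq
  \left(1-\frac{3^m}\beta\right)^{-2}L_\beta'(x^m).
$$
No hypothesis on the complex derivative is needed. With Kato's theorems,
this gives the predicted equality between the order of vanishing and the
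Selmer rank. (See Theorem \ref{theorem: main} and Corollaries
\ref{corollary: center} and \ref{corollary: Selmer} below.)

We regard the modular symbol $\{\infty,0\}$ as a bounded linear form $e$
on a representation of $\PGL(2,\Q_3)$. This point of view is due to
Breuil \cite{Breuil-special} and Emerton \cite{Emerton}, and it was
developed much further by Colmez and Wang \cite{CW}. We will first show
that an unexpected common zero allows us to divide $e$ by
$\gamma-\lambda$, where $\gamma$ is a diagonal matrix and $\lambda$ is a
scalar, without losing boundedness. We will then show that no such
division is possible. Here the main inputs are the irreducibility theorem
of Berger and Breuil \cite{BB} and Manin's relations, which force $e$ to
reduce to a boundary symbol on the socle of the reduction modulo $3$.
Generators of modular symbols were used by Stevens \cite{Stevens} to
prove nonvanishing modulo a prime, and congruences with Eisenstein
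series were used by Greenberg and Vatsal \cite{GV} to compute Iwasawa
invariants of ordinary forms.

Our results concern the pair. They do not say which of $L_\alpha$ and
$L_\beta$ attains the smaller order at a given point, and they give no
information on complex derivatives. The restriction to $p=3$ is explained
in Remark \ref{remark: three}.
\end{section}

\begin{section}{Modular symbols and $3$-adic $L$-functions}

\begin{Notation}
From now on $p=3$ and $k=2m+2$. Let $E$ be a finite extension of $\Q_3$
containing $\alpha$, $\beta$, the $a_n$, and the values of the character
under consideration. Let $\O$, $\varpi$ and $\F$ be its ring of integers,
a uniformizer and its residue field. Put
$$
  G=\PGL(2,\Q_3),\qquad K=\PGL(2,\Z_3),\qquad\Delta=\PGL(2,\Z[1/3]),
$$
and
$$
  \nn(b)=\SM1b01,\quad\nb(c)=\SM10c1,\quad\dd(a)=\SM a001,\quad
  \sigma=\SM0{-1}10,\quad\tau=\SM01{-1}1.
$$
Let $N$ and $\overline N$ be the groups of all $\nn(b)$ and all $\nb(c)$,
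and let $B$ be the upper triangular subgroup of $G$. The groups $N$ and
$\overline N$ generate the image $G^+$ of $\SL(2,\Q_3)$. We set
$\gamma=\dd(4)$, which lies in $G^+$. Note that $4$ generates $1+3\Z_3$
topologically. Also, $\Delta$ is dense in $G$, because $\pm1$ and $\pm3$
represent all square classes of $\Q_3^\times$.

Let $\omega:\Q_3^\times\to\{\pm1\}$ be the character with $\omega(3)=1$
and $\omega(a)\equiv a\pmod 3$ for units $a$. We also write $\omega$ for
the character $\omega\circ\det$ of $G$.
\end{Notation}

\begin{Lemma}\label{lemma: Hatada}
We have $a_3\equiv0$ and $a_\ell\equiv1+\ell\pmod\varpi$ for all primes
$\ell\neq3$. The roots $\alpha$ and $\beta$ are distinct, and neither of
them is an integral power of $3$.
\end{Lemma}

\begin{proof}
The congruences are in \cite{Hatada}, together with
$a_3\equiv4\pmod8$. The latter excludes $a_3^2=4\cdot3^{k-1}$, as
observed in \cite{Gouvea}. By Deligne's theorem, both roots have complex
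absolute value $3^{(k-1)/2}$, and $k$ is even.
\end{proof}

In particular, $\E_\alpha(\eta)$ and $\E_\beta(\eta)$ never vanish.

Let $V$ be the space of polynomials in $E[z]$ of degree at most $2m$. We
let $G$ act on $V$ by
$$
  (g^{-1}P)(z)=(\det g)^{-m}(cz+d)^{2m}P(gz),\qquad g=\SM abcd.
$$
Fix $\chi\in\{1,\omega\}$. For $r,s\in\PP^1(\Q)$, the period
$2\pi i\int_r^sf(z)P(z)\,dz$ is unchanged when an element of $\SL(2,\Z)$
is applied to $r$, $s$ and $P$. Take the part of this period on which
$\dd(-1)$ acts by $\chi(-1)$, and divide it by a suitable complex number
\cite{Manin,MTT}. We obtain a nonzero $E$-valued function $\Phi(r,s;P)$,
linear in $P$ and additive in the path, with
\begin{equation}\label{eq: Phi}
  \Phi(gr,gs;gP)=\chi(g)\Phi(r,s;P),\qquad g\in\PGL(2,\Z).
\end{equation}
By continued fractions, every path between cusps is a sum of
$\SL(2,\Z)$-translates of $\{\infty,0\}$. Hence $\Phi(r,s;P)$ is bounded
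as $r,s$ vary and $P$ ranges over $V\cap\O[z]$.

The cosets in $G/K$ are the vertices of a tree. Let $T$ be the operator
on $E[G/K]$ that sends a vertex to the sum of its four neighbors, and put
$$
  W=\bigl(E[G/K]/(T-3^{-m}a_3)\bigr)\otimes V\otimes\chi.
$$
Let $\Theta$ be the $\O[G]$-submodule of $W$ generated by the vectors
$[K]\otimes P$ with $P\in V\cap\O[z]$. We say that a linear form on $W$
is \emph{bounded} if it is bounded on $\Theta$.

\begin{Lemma}\label{lemma: e}
There are bounded linear forms $e_{r,s}$ on $W$ such that
$$
  e_{r,s}\bigl(g([K]\otimes P)\bigr)=\Phi(g^{-1}r,g^{-1}s;P),
  \qquad g\in\Delta.
$$
The form $e=e_{\infty,0}$ is nonzero and is invariant under $\dd(3)$ and
$\dd(-1)$. For all $v\in W$ it satisfies
\begin{equation}\label{eq: Manin}
  e(v)+e(\sigma v)=0,\qquad e(v)+e(\tau v)+e(\tau^2v)=0,
\end{equation}
and
\begin{equation}\label{eq: sup}
  \sup_{g\in G}|e(gv)|=\sup_{g\in K}|e(gv)|.
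\end{equation}
\end{Lemma}

\begin{proof}
Since $G/K=\Delta/\PGL(2,\Z)$, the formula defines a linear form on
$E[G/K]\otimes V\otimes\chi$ by \eqref{eq: Phi}. It satisfies
$e_{gr,gs}(gv)=e_{r,s}(v)$ for $g\in\Delta$. The neighbors of $K$ are the
cosets $hK$ with $h^{-1}z=3z$ or $h^{-1}z=(z-b)/3$, $b=0,1,2$. A change
of variables and the Hecke equation for $f$ give
$$
  \sum_h\Phi(h^{-1}r,h^{-1}s;h^{-1}P)=3^{-m}a_3\Phi(r,s;P).
$$
So $e_{r,s}$ descends to $W$. It is bounded because $\Phi$ is.

The elements $\dd(3)$ and $\dd(-1)$ fix $\infty$ and $0$, the element
$\sigma$ exchanges them, and $\tau$ permutes $\infty,0,1$ cyclically.
This gives the invariance and \eqref{eq: Manin}. Every $e_{r,s}(v)$ is a
finite sum of terms $e(hv)$ with $h\in\SL(2,\Z)$. Thus $e\neq0$.
Moreover, for $g\in\Delta$ we have $e(gv)=e_{g^{-1}\infty,g^{-1}0}(v)$,
so $|e(gv)|$ is at most the right-hand side of \eqref{eq: sup}. Since
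$\Delta$ is dense and $g\mapsto e(gv)$ is continuous, \eqref{eq: sup}
follows.
\end{proof}

We now recover $L_\alpha$ from $e$. The vertex $\nn(a)\dd(3^n)K$
corresponds to the disc $D=a+3^n\Z_3$ in $\Q_3$. Let $v_D$ be $3^{nm}$
times the class of this vertex. Write $D^+$ for the disc $a+3^{n-1}\Z_3$,
and let $D'$ run over the three maximal proper subdiscs of $D$. The
defining relations of the first factor of $W$ become
\begin{equation}\label{eq: tree}
  \sum_{D'}v_{D'}=a_3v_D-3^{2m}v_{D^+},
\end{equation}
and $\Theta$ is spanned over $\O$ by the vectors
\begin{equation}\label{eq: generators}
  v_D\otimes\left(\frac{z-a}{3^n}\right)^i,\qquad
  D=a+3^n\Z_3,\quad 0\le i\le2m.
\end{equation}

For an open set $U\subset\Q_3$, let $\LP(U)$ be the space of compactly
supported functions on $U$ that are locally polynomials of degree at most
$2m$. Since $\alpha\beta=3^{2m+1}$, the relation \eqref{eq: tree} shows
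that
$$
  \iota_\alpha(P\one_D)=\alpha^{-n}
  \left(v_D-\frac\beta3v_{D^+}\right)\otimes P
$$
is compatible with subdivision of discs. It therefore defines a linear
map $\iota_\alpha:\LP(\Q_3)\to W$. We define $\iota_\beta$ by exchanging
the roots. Directly from the definitions,
\begin{equation}\label{eq: inversion}
  (\alpha-\beta)\,v_D\otimes P
  =\alpha^{n+1}\iota_\alpha(P\one_D)-\beta^{n+1}\iota_\beta(P\one_D),
\end{equation}
and, for $a\in\Z_3^\times$,
\begin{equation}\label{eq: torus}
  \dd(3)\iota_\alpha(\phi)=\alpha\,\iota_\alpha(\phi(x/3)),\qquad
  \dd(a)\iota_\alpha(\phi)=\chi(a)a^m\iota_\alpha(\phi(x/a)).
\end{equation}
In particular, every linear form $\ell$ invariant under $\dd(3)$ satisfies
\begin{equation}\label{eq: Euler}
  \ell\bigl(\iota_\alpha(x^j\one_{\Z_3^\times})\bigr)
  =(1-3^j/\alpha)\,\ell\bigl(\iota_\alpha(x^j\one_{\Z_3})\bigr).
\end{equation}

\begin{Proposition}[{\cite{AV,Visik}, \cite[\S II.3]{Colmez}}]
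\label{proposition: Amice}
Let $0\le h<2m+1$. A linear form $\mu$ on $\LP(\Z_3^\times)$ is the
restriction of a distribution of order $h$ if and only if there is a
constant $C$ with
$$
  \left|\mu\left(\Bigl(\frac{x-a}{3^n}\Bigr)^i\one_{a+3^n\Z_3}\right)\right|
  \le C\,3^{nh}
$$
for all $a\in\Z_3^\times$, $n\ge1$ and $0\le i\le2m$. This distribution
is unique. The transform $\eta\mapsto\mu(\eta)$ identifies the
distributions of order $h$ with the analytic functions of growth
$O(\log^h)$.
\end{Proposition}

Put $\mu_\alpha=e\circ\iota_\alpha$. As $e$ is bounded, the restriction
of $\mu_\alpha$ to $\Z_3^\times$ satisfies this estimate with
$h=\ord_3\alpha$, and $h<2m+1$ by Lemma \ref{lemma: Hatada}. It is one of
the two sign components of the distribution of
\cite[Chapter I, \S10]{MTT}. By \eqref{eq: torus} and the invariance of
$e$ under $\dd(-1)$, its transform vanishes at $\eta$ unless
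\begin{equation}\label{eq: parity}
  \eta(-1)=(-1)^m\chi(-1).
\end{equation}
On the characters satisfying \eqref{eq: parity} we have
$L_\alpha(\eta)=\mu_\alpha(\eta)$. These characters form an open disc
$|X-1|<1$ with coordinate
$$
  X(\eta)=4^m/\eta(4).
$$
The two choices of $\chi$ account for all characters. A prime will denote
the derivative with respect to $X$. Another coordinate would multiply
$L_\alpha'$ and $L_\beta'$ by the same nonzero factor.
\end{section}

\begin{section}{Dividing the modular symbol}

In this section we fix a character $\eta$, choose $\chi$ according to
\eqref{eq: parity}, and put $\lambda=X(\eta)\in1+\varpi\O$. We begin with
the local linear form that accounts for the factors $\E_\alpha$ and
$\E_\beta$.

\begin{Lemma}\label{lemma: local form}
Suppose that $\eta=x^j\psi$ is critical. There is a linear form $\ell$ on
$W$, invariant under $\dd(3)$ and $\dd(-1)$, such that
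$$
  \ell(\gamma v)=\lambda\ell(v),\qquad
  \ell(\iota_\alpha\eta)=\E_\alpha(\eta),\qquad
  \ell(\iota_\beta\eta)=\E_\beta(\eta).
$$
Here $\eta$ is extended by zero outside $\Z_3^\times$.
\end{Lemma}

\begin{proof}
Let $3^\nu$ be the conductor of $\psi$. We construct a function $w$ on
discs that satisfies the relations \eqref{eq: tree} and
$$
  w(3D)=3^jw(D),\qquad w(aD)=\psi(a)^{-1}w(D)\quad(a\in\Z_3^\times).
$$
The discs $D_r=1+3^r\Z_3$, $r\ge0$, represent the orbits of
$\Q_3^\times$. Put $w(D_r)=0$ for $r<\nu$ and $w(D_\nu)=1$. For $r<\nu$,
both sides of the relation at $D_r$ vanish. (When $r=\nu-1$, the
left-hand side is the sum of a nontrivial character.) For $r\ge\nu$, we
define $w(D_{r+1})$ by the relation at $D_r$.

Now set $\ell(v_D\otimes z^j)=w(D)$, and $\ell(v_D\otimes z^i)=0$ for
$i\neq j$. Then $\ell$ is invariant under $\dd(3)$, and
$\ell(\dd(a)v)=\chi(a)a^m\eta(a)^{-1}\ell(v)$ for units $a$. This factor
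is $1$ for $a=-1$ and $\lambda$ for $a=4$. If $\nu=0$, then
$$
  \ell\bigl(\iota_\alpha(x^j\one_{\Z_3})\bigr)=1-\beta/3^{j+1}
  =1-3^{k-2-j}/\alpha,
$$
and \eqref{eq: Euler} gives $\ell(\iota_\alpha\eta)=\E_\alpha(\eta)$. If
$\nu>0$, then $\ell(\iota_\alpha\eta)=2\cdot3^{\nu-1}\alpha^{-\nu}$, and
we divide $\ell$ by $2\cdot3^{\nu-1}$. The same computation applies to
$\beta$.
\end{proof}

\begin{Proposition}\label{proposition: division}
Assume that $L_\alpha(\eta)=L_\beta(\eta)=0$. If $\eta$ is critical,
assume in addition that
\begin{equation}\label{eq: proportional}
  L_\alpha'(\eta)/\E_\alpha(\eta)=L_\beta'(\eta)/\E_\beta(\eta).
\end{equation}
Then there is a bounded linear form $\widetilde e$ on $W$, invariant
under $\dd(3)$ and $\dd(-1)$, such that
\begin{equation}\label{eq: division}
  e(v)=\widetilde e(\gamma v-\lambda v),\qquad v\in W.
\end{equation}
\end{Proposition}

\begin{proof}
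Let $(R\phi)(x)=4^m\phi(x/4)$. By \eqref{eq: torus} we have
$\gamma\iota_\alpha=\iota_\alpha R$, and likewise for $\beta$. The
operators $\gamma$ on $W$ and $R$ on $\LP(\Q_3)$ are locally finite and
semisimple. Their eigenvalues have the form $4^{m-i}\zeta$, where
$0\le i\le2m$ and $\zeta$ is a root of unity of $3$-power order. Thus
$$
  W=\ker(\gamma-\lambda)\oplus(\gamma-\lambda)W,
$$
and $\LP(\Z_3^\times)$ decomposes in the same way under $R-\lambda$. If
$\eta$ is not critical, the kernels are zero. If $\eta$ is critical, the
kernel of $R-\lambda$ on $\LP(\Z_3^\times)$ is spanned by $\eta$ and
$\eta\omega$.

We first check that $e$ vanishes on $\ker(\gamma-\lambda)$. We may assume
that $\eta=x^j\psi$ is critical. By \eqref{eq: inversion}, the images of
$\iota_\alpha$ and $\iota_\beta$ span $W$. By semisimplicity, it is then
enough to show that $\mu_\alpha$ and $\mu_\beta$ kill every
$\phi\in\LP(\Q_3)$ with $R\phi=\lambda\phi$. Such a function is a linear
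combination of dilates of $\eta$ and $\eta\omega$ by powers of $3$,
together with $x^j\one_{\Z_3}$ when $\psi(4)=1$. We have
$\mu_\alpha(\eta)=0$ by assumption and $\mu_\alpha(\eta\omega)=0$ by
parity. The dilates are handled by \eqref{eq: torus}. If $\psi(4)=1$,
then $x^j\one_{\Z_3^\times}$ is $\eta$ or $\eta\omega$, so
\eqref{eq: Euler} and Lemma \ref{lemma: Hatada} give
$\mu_\alpha(x^j\one_{\Z_3})=0$. The same holds for $\beta$.

Consequently there is a unique linear form $\widetilde e_0$ that
satisfies \eqref{eq: division} and vanishes on $\ker(\gamma-\lambda)$.
By uniqueness, it is invariant under $\dd(3)$ and $\dd(-1)$. If $\eta$ is
not critical, put $\widetilde e=\widetilde e_0$. Otherwise put
$\widetilde e=\widetilde e_0+c\,\ell$, where $\ell$ is given by Lemma
\ref{lemma: local form} and $c$ is the common value in
\eqref{eq: proportional}. In both cases $\widetilde e$ has the required
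invariance and satisfies \eqref{eq: division}.

It remains to prove that $\widetilde e$ is bounded. The function
$L_\alpha/(X-\lambda)$ is analytic on our disc of characters. It has the
same growth as $L_\alpha$, since $|X-\lambda|$ is bounded below near the
boundary. Extend it by zero on the other disc. By Proposition
\ref{proposition: Amice}, it is the transform of a distribution
$\widetilde\mu_\alpha$ of order $\ord_3\alpha$. Comparing transforms, we
get $\widetilde\mu_\alpha\circ(R-\lambda)=\mu_\alpha$. Hence
$\widetilde\mu_\alpha$ and $\widetilde e\circ\iota_\alpha$ agree on
$(R-\lambda)\LP(\Z_3^\times)$. When $\eta$ is critical they also agree on
the kernel, since both vanish on $\eta\omega$ and
$$
  \widetilde\mu_\alpha(\eta)=L_\alpha'(\eta)=c\,\E_\alpha(\eta)
  =\widetilde e(\iota_\alpha\eta).
$$
Therefore $\widetilde e\circ\iota_\alpha=\widetilde\mu_\alpha$ on
$\LP(\Z_3^\times)$, and similarly for $\beta$.

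By Proposition \ref{proposition: Amice} and \eqref{eq: inversion}, the
form $\widetilde e$ is now bounded on the vectors \eqref{eq: generators}
with $D\subset\Z_3^\times$. It is bounded on those with $D=\Z_3$, as
they span a finitely generated $\O$-module. A power of $\dd(3)$ carries
any of the vectors \eqref{eq: generators} to one of these two kinds.
Hence $\widetilde e$ is bounded.
\end{proof}
\end{section}

\begin{section}{The modular symbol modulo $3$}

We will now show that \eqref{eq: division} has no bounded invariant
solution. Let $\Sp$ be the Steinberg representation of $G$ over $\F$,
that is, the quotient of $C^\infty(\PP^1(\Q_3),\F)$ by the constants. Its
restriction to $B$ is $C_c^\infty(\Q_3,\F)$, with $B$ acting by
translations and dilations. We need two results from representation
theory.

\begin{Proposition}[{\cite{BB,Berger}}]\label{proposition: BB}
The completion $\Pi$ of $W$ with respect to $\Theta$ is a nonzero,
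admissible, topologically irreducible Banach representation of $G$. Its
reduction modulo $\varpi$ has the four Jordan--H\"older factors
$$
  1,\qquad\omega,\qquad\Sp,\qquad\Sp\otimes\omega,
$$
each with multiplicity one.
\end{Proposition}

Let us explain how the cited theorems apply. In the notation of
\cite{Breuil-II}, the space $W$ is the twist of $\Pi_{k,a_3}$ by the
unitary character $\chi\cdot(\det\cdot|\det|)^{-m}$. By Lemma
\ref{lemma: Hatada}, $a_3$ is not a unit and $\alpha\neq\beta$, so the
first assertion is the main theorem of \cite{BB}. The corresponding
crystalline representation is, up to duality, the restriction to
$\mathrm{Gal}(\overline\Q_3/\Q_3)$ of the Galois representation of $f$
\cite{Saito}. By Lemma \ref{lemma: Hatada}, its semisimplified reduction
is the sum of the trivial and the cyclotomic character. Berger
\cite{Berger} proved that reduction is compatible with Breuil's
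correspondence modulo $p$. For $p=3$, that correspondence attaches to
this sum the four factors above. The twist only permutes them.

\begin{Proposition}[{\cite[Theorem 1.1]{Paskunas}}]
\label{proposition: Borel}
The restriction of $\Sp$ to $B$ is irreducible. For every smooth
representation $\pi$ of $G$ over $\F$,
$$
  \Hom_B(\Sp,\pi)\simeq\Hom_G\bigl(C^\infty(\PP^1(\Q_3),\F),\pi\bigr).
$$
\end{Proposition}

It follows that $\Sp$ has no nonzero $N$-coinvariants, and that $\Sp$ and
$\Sp\otimes\omega$ are not isomorphic as representations of $B$.

Bounded linear forms on $W$ extend continuously to $\Pi$, and Lemma
\ref{lemma: e} remains valid there. We use $e$ itself to choose a lattice
in $\Pi$.

\begin{Lemma}\label{lemma: norm}
The formula $\|v\|=\sup_{g\in G}|e(gv)|$ gives a $G$-invariant norm that
defines the topology of $\Pi$.
\end{Lemma}

\begin{proof}
The set $\{v:\|v\|=0\}$ is a closed $G$-stable subspace. It is proper
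because $e\neq0$, so it is zero. By \eqref{eq: sup}, the continuous
$K$-equivariant map
$$
  \Pi\longrightarrow C(K,E),\qquad v\longmapsto(g\mapsto e(gv)),
$$
is injective, and $\|\cdot\|$ is the pullback of the supremum norm. A
continuous equivariant map between admissible Banach representations of
$K$ has closed image \cite{ST}. The open mapping theorem now gives the
lemma.
\end{proof}

Let $\Pi^0$ be the unit ball of this norm and put
$\overline\Pi=\Pi^0/\varpi\Pi^0$. Commensurable lattices have the same
semisimplified reduction, so $\overline\Pi$ has the four factors of
Proposition \ref{proposition: BB}. The form $e$ is integral on $\Pi^0$.
By \eqref{eq: sup}, its reduction $\overline e$ has the property
\begin{equation}\label{eq: separation}
  \text{$\overline e$ is nonzero on every nonzero $K$-stable subspace of
  $\overline\Pi$.}
\end{equation}
For $x\in\PP^1(\F_3)$, let $\phi_x\in\Sp$ be the class of the
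characteristic function of the residue disc of $x$.

\begin{Lemma}\label{lemma: socle}
The only irreducible subrepresentation of $\overline\Pi$ is $\Sp$, and on
it $\overline e(\phi_\infty)\neq0$.
\end{Lemma}

\begin{proof}
On a subrepresentation isomorphic to $1$ or $\omega$, the element
$\sigma$ acts trivially. Then $2\overline e=0$ there by
\eqref{eq: Manin}, contrary to \eqref{eq: separation}.

Consider a subrepresentation isomorphic to $\Sp$ or $\Sp\otimes\omega$,
and put $c_x=\overline e(\phi_x)$. The $\phi_x$ span a $K$-stable
subspace, so the $c_x$ are not all zero. The relations \eqref{eq: Manin}
give
$$
  c_0+c_\infty=0,\qquad c_1+c_{-1}=0,\qquad c_\infty+c_0+c_1=0.
$$
Hence $c_1=c_{-1}=0$ and $c_\infty=-c_0\neq0$. In $\Sp\otimes\omega$ we
have $\dd(-1)\phi_\infty=-\phi_\infty$, and the invariance of
$\overline e$ would force $c_\infty=0$. So only $\Sp$ can occur.
\end{proof}

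\begin{Lemma}\label{lemma: no quotient}
If $\pi\subset\overline\Pi$ is a $B$-stable subspace of finite
codimension, then $\Hom_B(\pi,\Sp)=0$.
\end{Lemma}

\begin{proof}
As a representation of $B$, the space $\pi$ has $\Sp$ and
$\Sp\otimes\omega$ as factors exactly once each. Its other factors are
among $1$ and $\omega$. The kernel of a nonzero map $\pi\to\Sp$ would
thus contain an irreducible representation of $B$ isomorphic to $1$,
$\omega$ or $\Sp\otimes\omega$.

In the first two cases we get a vector fixed by $N$ and by an open
subgroup of $G$, hence by $G^+$. As $G=G^+B$, the line that it spans is
$G$-stable. In the third case, Proposition \ref{proposition: Borel} gives
a nonzero $G$-map from $C^\infty(\PP^1(\Q_3),\F)\otimes\omega$ to
$\overline\Pi$. Either way, $\overline\Pi$ has a nonzero
subrepresentation in which $\Sp$ does not occur. This contradicts Lemma
\ref{lemma: socle}.
\end{proof}

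The next proof adapts the usual argument for compact support in a
Kirillov model.

\begin{Lemma}\label{lemma: invariance}
Let $n\ge1$ and let $\xi:\Q_3^\times\to1+\varpi\O$ be a continuous
character. Suppose that $\varepsilon:\Pi^0\to\varpi^{-n}\O/\O$ is
$\O$-linear and that $\varepsilon(\dd(a)v)=\xi(a)\varepsilon(v)$ for all
$a$ and $v$. Then $\varepsilon$ is invariant under $G^+$.
\end{Lemma}

\begin{proof}
The map $\varepsilon$ factors through the smooth representation
$M=\Pi^0/\varpi^n\Pi^0$. For $v\in M$, define a locally constant function
on $\Q_3$ by $F_v(x)=\varepsilon(\nn(-x)v)$. Then
$$
  F_{\nn(b)v}(x)=F_v(x-b),\qquad F_{\dd(a)v}(x)=\xi(a)F_v(x/a).
$$
The second formula and the smoothness of $v$ give $F_v(ax)=F_v(x)$ for
all $a$ in a neighborhood of $1$ that does not depend on $x$. Hence
$F_v(x-b)=F_v(x)$ when $|x|$ is large.

Let $M'$ be the submodule spanned by all $\nn(b)v-v$. We have obtained a
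$B$-equivariant map
$$
  M'\longrightarrow C_c^\infty(\Q_3,\varpi^{-n}\O/\O)\otimes\xi,
  \qquad v\longmapsto F_v.
$$
The target has finite length and all its factors are $\Sp$. If the map
were nonzero, there would be a $B$-equivariant surjection $M'\to\Sp$,
which necessarily kills $\varpi M'$.

Now $M/M'$ is finite, because $N$-coinvariants are right exact and vanish
for $\Sp$ and $\Sp\otimes\omega$. Therefore
$(M'\cap\varpi M)/\varpi M'$ is finite, and its image in $\Sp$ is zero.
The surjection would then factor through the image of $M'$ in
$\overline\Pi$, which has finite codimension. This is excluded by Lemma
\ref{lemma: no quotient}.

Thus $\varepsilon(v)=F_v(0)=0$ for $v\in M'$, that is, $\varepsilon$ is
invariant under $N$. The map $v\mapsto\varepsilon(\sigma v)$ satisfies
the hypothesis with $\xi^{-1}$ in place of $\xi$. So $\varepsilon$ is
also invariant under $\overline N$, and hence under $G^+$.
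\end{proof}

\begin{Proposition}\label{proposition: no division}
Let $\lambda\in1+\varpi\O$. No bounded linear form $\widetilde e$ on $W$
that is invariant under $\dd(3)$ and $\dd(-1)$ satisfies
\eqref{eq: division}.
\end{Proposition}

\begin{proof}
Suppose that $\widetilde e$ is such a form. By Lemma \ref{lemma: norm},
it maps $\Pi^0$ into $\varpi^{-n}\O$ for some $n\ge1$. Let $\varepsilon$
be its reduction modulo $\O$. As $e$ is integral on $\Pi^0$, we have
$\varepsilon(\gamma v)=\lambda\varepsilon(v)$. Lemma
\ref{lemma: invariance} therefore applies, with $\xi(3)=\xi(-1)=1$ and
$\xi(4)=\lambda$. It shows that for $g\in G^+$ the linear form
$$
  d_g(v)=\widetilde e(gv-v)
$$
is integral on $\Pi^0$. Let $\overline d_g$ be its reduction, a linear
form on $\overline\Pi$.

Since $\gamma\in G^+$, the form $y=e-d_\gamma=(1-\lambda)\widetilde e$ is
also integral. For $g\in G^+$ and $v\in\Pi^0$,
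$$
  y(gv-v)=(1-\lambda)d_g(v)\in\varpi\O.
$$
Thus the reduction of $y$ is invariant under $N$, and so it vanishes on
$\Sp$. By Lemma \ref{lemma: socle},
\begin{equation}\label{eq: nonzero}
  \overline d_\gamma(\phi_\infty)=\overline e(\phi_\infty)\neq0.
\end{equation}

On the other hand, $d_{gg'}(v)=d_g(g'v)+d_{g'}(v)$. Hence
$h(g)=\overline d_g(\phi_\infty)$ is a homomorphism from the stabilizer
of $\phi_\infty$ in $G^+$ to the additive group of $\F$. This stabilizer
contains $\gamma$, $\nn(\Z_3)$ and $\nb(3\Z_3)$. In $G$ we have the
identity
$$
  \nn(1)\,\nb(-3)=\nb(3/2)\,\gamma\,\nn(-1/2).
$$
Since $\F$ has characteristic $3$, it follows that
$$
  h(\gamma)=h(\nn(3/2))+h(\nb(-9/2))=3h(\nn(1/2))+3h(\nb(-3/2))=0.
$$
This contradicts \eqref{eq: nonzero}.
\end{proof}
\end{section}

\begin{section}{Common zeros of $L_\alpha$ and $L_\beta$}

\begin{Theorem}\label{theorem: main}
Let $f$ be a normalized cuspidal Hecke eigenform on $\SL(2,\Z)$, let
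$L_\alpha$ and $L_\beta$ be its $3$-adic $L$-functions, and let
$\eta:\Z_3^\times\to\overline\Q_3^\times$ be a continuous character.
\begin{enumerate}
\item If $\eta$ is not critical, then $L_\alpha(\eta)$ and
$L_\beta(\eta)$ are not both zero.
\item If $\eta=x^j\psi$ is critical and $L(f,\overline\psi,j+1)=0$, then
$$
  \frac{L_\alpha'(\eta)}{\E_\alpha(\eta)}\neq
  \frac{L_\beta'(\eta)}{\E_\beta(\eta)}.
$$
\end{enumerate}
Thus $\min(\ord_\eta L_\alpha,\ord_\eta L_\beta)$ is $1$ at the critical
characters where the complex $L$-value vanishes, and is $0$ at all other
characters.
\end{Theorem}

\begin{proof}
If (1) or (2) failed, the hypotheses of Proposition
\ref{proposition: division} would hold. In case (2), the vanishing of
$L_\alpha(\eta)$ and $L_\beta(\eta)$ comes from
\eqref{eq: interpolation}. The resulting form $\widetilde e$ would
contradict Proposition \ref{proposition: no division}. The last assertion
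follows from (1), (2) and \eqref{eq: interpolation}.
\end{proof}

\begin{Corollary}\label{corollary: center}
For every integer $j$ with $j<0$ or $j>k-2$, we have
$(L_\alpha(x^j),L_\beta(x^j))\neq(0,0)$. Moreover, let $\eta=x^m$ if
$k\equiv2\pmod4$, and $\eta=x^m\omega$ if $k\equiv0\pmod4$. Then both
functions vanish at $\eta$, and at least one of them has a simple zero
there.
\end{Corollary}

\begin{proof}
The first statement is Part (1) of the theorem. The root numbers of $f$
and of its twist by $\omega$ are $(-1)^{k/2}$ and $-(-1)^{k/2}$. So the
complex $L$-value attached to $\eta$ vanishes, and Part (2) applies.
\end{proof}

We finish with the comparison with Selmer groups. Let $V_f$ be the
$3$-adic Galois representation with $L(V_f,s)=L(f,s)$. We regard $\eta$
as a Galois character through the cyclotomic character and put
$V_\eta=V_f(k-1)\otimes\eta^{-1}$. Let
$\Lambda=\O[[\Z_3^\times]]\otimes E$, viewed as a ring of functions of
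$\eta$. Let $\mathbf H^i$ be the Iwasawa cohomology of $V_f(k-1)$ over
$\Z[\mu_{3^\infty},1/3]$. A class $y\in\mathbf H^1$ has specializations
$y_\eta\in H^1(\Z[1/3],V_\eta)$.

\begin{Proposition}[{\cite[Theorems 12.4, 12.5, 16.4 and 16.6]{Kato}}]
\label{proposition: Kato}
The $\Lambda$-module $\mathbf H^1$ is free of rank one. There are a class
$\mathbf z\in\mathbf H^1$ and $\Lambda$-linear maps $\mathcal L_\alpha$
and $\mathcal L_\beta$ from $\mathbf H^1$ to analytic functions of $\eta$
with the following properties.
\begin{enumerate}
\item $\mathcal L_\alpha(\mathbf z)=L_\alpha$ and
$\mathcal L_\beta(\mathbf z)=L_\beta$.
\item For $y\in\mathbf H^1$ and critical $\eta$, the numbers
$\mathcal L_\alpha(y)(\eta)/\E_\alpha(\eta)$ and
$\mathcal L_\beta(y)(\eta)/\E_\beta(\eta)$ are equal. They vanish if and
only if the dual exponential of $y_\eta$ at $3$ vanishes.
\item If $\mathbf z$ generates $\mathbf H^1$, then $\mathbf H^2=0$.
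\end{enumerate}
\end{Proposition}

Here the two sign components of Kato's class are scaled to match our
periods. Part (3) is \cite[Theorem 12.5(3)]{Kato}, whose local term is
zero because $f$ has good reduction at $3$.

\begin{Corollary}\label{corollary: Selmer}
For every $\eta$, the class $\mathbf z_\eta$ is nonzero and spans
$H^1(\Z[1/3],V_\eta)$. For every critical $\eta$,
$$
  \min(\ord_\eta L_\alpha,\ord_\eta L_\beta)=\dim H^1_f(\Q,V_\eta).
$$
\end{Corollary}

\begin{proof}
Write $\mathbf z=Fy$, where $y$ generates $\mathbf H^1$ and
$F\in\Lambda$. Suppose that $F(\eta)=0$. Then
$L_\alpha(\eta)=L_\beta(\eta)=0$, so $\eta$ is critical by Theorem
\ref{theorem: main}(1), and the complex $L$-value vanishes. But
$L_\alpha'(\eta)=F'(\eta)\mathcal L_\alpha(y)(\eta)$, and likewise for
$\beta$. Part (2) of Proposition \ref{proposition: Kato} then contradicts
Theorem \ref{theorem: main}(2). Hence $F$ has no zeros, and it is a unit
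by the Weierstrass preparation theorem.

Thus $\mathbf z$ generates $\mathbf H^1$, and $\mathbf H^2=0$. The
specialization of $\mathbf H^1$ at $\eta$ injects into
$H^1(\Z[1/3],V_\eta)$, and the cokernel is a submodule of $\mathbf H^2$.
This proves the first statement.

Let $\eta$ be critical. The kernel of the dual exponential is
$H^1_g(\Q_3,V_\eta)$. It equals $H^1_f(\Q_3,V_\eta)$, since neither
$\alpha$ nor $\beta$ is a power of $3$. Therefore $H^1_f(\Q,V_\eta)$ has
dimension $1$ if $L_\alpha(\eta)=0$ and dimension $0$ otherwise. By
Theorem \ref{theorem: main}, this is the order of the pair.
\end{proof}

\begin{Remark}\label{remark: three}
The choice $p=3$ is used in two essential ways. First, the reduction in
Proposition \ref{proposition: BB} is the same for all $f$, and Manin's
relations on the four points of $\PP^1(\F_3)$ determine its socle.
Second, the characters of $\Z_3^\times$ of a given parity form a single
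disc. For larger $p$ they form $(p-1)/2$ discs, and a common zero on just
one of them does not allow us to divide $e$.
\end{Remark}
\end{section}

\begin{thebibliography}{99}

\bibitem{AV} Y. Amice and J. V\'elu, \emph{Distributions $p$-adiques
associ\'ees aux s\'eries de Hecke}, Ast\'erisque \textbf{24--25} (1975).

\bibitem{Berger} L. Berger, \emph{Repr\'esentations modulaires de
$\mathrm{GL}_2(\mathbf Q_p)$ et repr\'esentations galoisiennes de
dimension $2$}, Ast\'erisque \textbf{330} (2010).

\bibitem{BB} L. Berger and C. Breuil, \emph{Sur quelques
repr\'esentations potentiellement cristallines de
$\mathrm{GL}_2(\mathbf Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem{Breuil-II} C. Breuil, \emph{Sur quelques repr\'esentations
modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbf Q_p)$. II}, J. Inst.
Math. Jussieu \textbf{2} (2003).

\bibitem{Breuil-special} C. Breuil, \emph{S\'erie sp\'eciale $p$-adique
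et cohomologie \'etale compl\'et\'ee}, Ast\'erisque \textbf{331} (2010).

\bibitem{Colmez} P. Colmez, \emph{Fonctions d'une variable $p$-adique},
Ast\'erisque \textbf{330} (2010).

\bibitem{CW} P. Colmez and S. Wang, \emph{Une factorisation de la
cohomologie compl\'et\'ee et du syst\`eme de Beilinson-Kato}, preprint,
2021.

\bibitem{Emerton} M. Emerton, \emph{$p$-adic $L$-functions and unitary
completions of representations of $p$-adic reductive groups}, Duke Math.
J. \textbf{130} (2005).

\bibitem{EPW} M. Emerton, R. Pollack, and T. Weston, \emph{Variation of
Iwasawa invariants in Hida families}, Invent. Math. \textbf{163} (2006).

\bibitem{FW} O. Fouquet and X. Wan, \emph{The Iwasawa main conjecture for
universal families of modular motives}, preprint, 2021.

\bibitem{Gealy} M. Gealy, \emph{On the Tamagawa number conjecture for
motives attached to modular forms}, Ph.D. thesis, California Institute of
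Technology, 2006.

\bibitem{Gouvea} F. Gouv\^ea, \emph{Where the slopes are}, J. Ramanujan
Math. Soc. \textbf{16} (2001).

\bibitem{GV} R. Greenberg and V. Vatsal, \emph{On the Iwasawa invariants
of elliptic curves}, Invent. Math. \textbf{142} (2000).

\bibitem{Hatada} K. Hatada, \emph{Eigenvalues of Hecke operators on
$\mathrm{SL}(2,\mathbf Z)$}, Math. Ann. \textbf{239} (1979).

\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta
functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem{Kobayashi} S. Kobayashi, \emph{The $p$-adic Gross--Zagier
formula for elliptic curves at supersingular primes}, Invent. Math.
\textbf{191} (2013).

\bibitem{KP} M. Kurihara and R. Pollack, \emph{Two $p$-adic $L$-functions
and rational points on elliptic curves with supersingular reduction},
$L$-functions and Galois representations, London Math. Soc. Lecture Note
Ser. \textbf{320}, 2007.

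\bibitem{Manin} Yu. Manin, \emph{Periods of cusp forms, and $p$-adic
Hecke series}, Mat. Sb. \textbf{92} (1973).

\bibitem{MTT} B. Mazur, J. Tate, and J. Teitelbaum, \emph{On $p$-adic
analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math.
\textbf{84} (1986).

\bibitem{Nakamura} K. Nakamura, \emph{Zeta morphisms for rank two
universal deformations}, Invent. Math. \textbf{234} (2023).

\bibitem{Paskunas} V. Pa\v sk\=unas, \emph{On the restriction of
representations of $\mathrm{GL}_2(F)$ to a Borel subgroup}, Compos. Math.
\textbf{143} (2007).

\bibitem{PR-points} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques d'une
courbe elliptique et points rationnels}, Ann. Inst. Fourier \textbf{43}
(1993).

\bibitem{PR-book} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des
repr\'esentations $p$-adiques}, Ast\'erisque \textbf{229} (1995).

\bibitem{Pollack} R. Pollack, \emph{On the $p$-adic $L$-function of a
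modular form at a supersingular prime}, Duke Math. J. \textbf{118}
(2003).

\bibitem{Saito} T. Saito, \emph{Modular forms and $p$-adic Hodge theory},
Invent. Math. \textbf{129} (1997).

\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Banach space
representations and Iwasawa theory}, Israel J. Math. \textbf{127} (2002).

\bibitem{Stevens} G. Stevens, \emph{The cuspidal group and special values
of $L$-functions}, Trans. Amer. Math. Soc. \textbf{291} (1985).

\bibitem{Visik} M. Vi\v sik, \emph{Nonarchimedean measures associated
with Dirichlet series}, Mat. Sb. \textbf{99} (1976).

\end{thebibliography}

\end{document}
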